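# Better Coalition Matchings for 3D Heterogeneous Multiplayer Reach-Avoid Differential Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper revisits the assignment problem behind matching-based capture in a 3D reach-avoid game with heterogeneous players. Disjoint coalitions of at most three pursuers must be matched with as many evaders as possible. Yan, Duan, Shi, Zhong and Bullo stated a $1/3$-approximation, and the best general algorithm for 4-set packing gives $3/5-\varepsilon$. We give a randomized polynomial-time algorithm with ratio $3/5+\delta$, where $\delta>0$ is an absolute but very small constant. The algorithm beats the local-search ratio $3/(k+1)$ for $k$-set packing for every $k\ge3$, including the ratio $3/4$ for 3-dimensional matching. We then ask whether the ratio $1-\varepsilon$ is attainable. Unless P = NP, it is not, even for games with point capture, one evader speed and two pursuer speeds. It becomes attainable once the speeds and capture radii of the pursuers are multiplied by $1+\varepsilon$, with no further assumption on positions, speeds or radii.

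## 1 Introduction

*Problem description and motivation:* Consider a team of pursuers that must stop a team of slower evaders from crossing a plane in $\mathbb R^3$. The players differ in speed, and the pursuers differ in capture radius. Yan, Duan, Shi, Zhong and Bullo [1] split this game into subgames with one evader and showed that three pursuers suffice in every subgame that can be won. They then assigned disjoint pursuit coalitions to evaders, calling this problem *maximum bipartite matching with conflict graph* (MBMC). The size of the assignment is the number of evaders that the pursuit team is certain to stop. This paper asks how close to the optimum a polynomial-time algorithm can come.

*Literature review:* Matchings entered reach-avoid games through the pairwise outcomes of Chen, Zhou and Tomlin [2], and coalitions were added in [3]. The subgame with one slow evader is now well understood; see [4, 5] and the references there.

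For MBMC, Theorem 4.2 of [1] states the ratio $1/3$ for a sequential algorithm, and $1/2$ when coalitions of two suffice. That algorithm is reused in [6, 7]. Its later stages apply a maximum-flow routine to overlapping coalitions, and a flow does not by itself keep them disjoint. Nothing below relies on it. The hardness results of [1] concern abstract graphs, which are not shown to arise from positions of players.

MBMC is a case of 4-set packing. For $k$-set packing, Hurkens and Schrijver [8] obtained the ratio $2/k-\varepsilon$. Local search with larger exchanges gives $3/(k+1)-\varepsilon$, in quasi-polynomial time by [9] and in polynomial time by Cygan [10] and by Fürer and Yu [11]. For large $k$, the optimal ratio was recently shown to be $(4+o(1))/k$ under standard complexity assumptions [12, 13]. For $k=3$ and $k=4$, the best guarantees we know of remain $3/4-\varepsilon$ and $3/5-\varepsilon$; see [14] for a recent account of $k=3$. Thus the bound to beat for MBMC is $3/5$.

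*Contributions:* The results are the following.

i) Under the assumptions of [1], MBMC has a randomized $(3/5+\delta)$-approximation. The ratio is $3/4+\delta$ when coalitions of two suffice. Both bounds follow from a new algorithm for $k$-set packing (Theorem 4.2).

ii) The statement one would most want, a $(1-\varepsilon)$-approximation for every $\varepsilon>0$, is false for actual games unless P = NP (Theorem 4.1).

iii) That statement becomes true when the pursuers receive an arbitrarily small advantage (Theorem 5.1). By ii), the advantage cannot be dropped.

The constant $\delta$ is extremely small, and the optimal ratio without an advantage is not determined here. As in [1], the benchmark is the optimal matching, not the value of the full game with consecutive captures.

*Paper organization:* Section 2 describes the game, and Section 3 restates the winning condition against one evader. Section 4 contains the hardness result and the new algorithm. Section 5 treats pursuers with a small advantage, and Section 6 concludes. Two proofs are postponed to the appendices.

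*Notation:* The Euclidean norm is $\|\cdot\|$, and $t_+=\max\{t,0\}$. A *packing* is a family of pairwise disjoint sets. A *fractional packing* $\psi$ gives nonnegative weights $\psi_T$ to sets so that each element $u$ has *load* $\psi(u)=\sum_{T\ni u}\psi_T\le1$. Its value is $|\psi|=\sum_T\psi_T$. It is *$\theta$-thin* if $\sum_{T\ni u,u'}\psi_T\le\theta$ for all distinct elements $u,u'$. The ratio of a randomized algorithm refers to the expected size of its output.

## 2 Problem Description

### 2.1 Multiplayer Reach-Avoid Differential Games

Pursuers $P_i$ and evaders $E_j$ move in $\mathbb R^3$ according to
$$\dot{\mathbf x}_{P_i}=v_{P_i}\mathbf u_{P_i},\qquad \dot{\mathbf x}_{E_j}=v_{E_j}\mathbf u_{E_j},$$
where the controls are unit vectors. The evaders try to reach $\Omega_{\rm goal}=\{z\le0\}$, whose boundary is the plane $\mathcal T=\{z=0\}$. Pursuer $P_i$ captures an evader that comes within distance $r_i\ge0$ of it.

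### 2.2 Assumptions

From now on $\mathbf x_{P_i}$ and $\mathbf x_{E_j}$ denote initial positions, and all data are rational. We keep the hypotheses of [1].

**Assumption 2.1** (Deployment and Speeds). The players start at distinct points. Every evader has height $z_{E_j}>0$. For all $i$ and $j$, we have $\|\mathbf x_{E_j}-\mathbf x_{P_i}\|>r_i$ and $\alpha_{ij}=v_{P_i}/v_{E_j}>1$.

### 2.3 A Useful Lemma

Let $\mathcal H$ be a family of nonempty sets of size at most $k$, and let $A\subseteq\mathcal H$ be a packing. Join $S\in A$ to $T\in\mathcal H\setminus A$ whenever they intersect. In this bipartite graph, let $N(X)$ be the neighborhood of $X$, and let $N[X]=X\cup N(X)$. A packing $X\subseteq\mathcal H\setminus A$ is *improving* if $|N(X)|<|X|$. In that case $(A\setminus N(X))\cup X$ is a larger packing.

**Lemma 2.1** (Search for Improvements, Cygan [10]). *Fix $k$ and $w$. Given $\mathcal H$, $A$ and an integer $r$, one can find an improving packing in time $2^{O(r)}|\mathcal H|^{O(1)}$ whenever there is an improving $X$ with $|X|\le r$ such that $N[X]$ induces a graph of pathwidth at most $w$.*

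## 3 Multiple Pursuers Versus One Evader

Put
$$R_{ij}(\mathbf x)=r_i+\alpha_{ij}\|\mathbf x-\mathbf x_{E_j}\|,\qquad f_{ij}(\mathbf x)=\|\mathbf x-\mathbf x_{P_i}\|-R_{ij}(\mathbf x).$$
The closed evasion space of $E_j$ against a coalition $s$ is
$$\bar{\mathbb E}(s,j)=\{\mathbf x\mid f_{ij}(\mathbf x)\ge0\text{ for all }i\in s\}.$$
As in the graph of [1], $s$ *wins* against $E_j$ if $|\bar{\mathbb E}(s,j)\cap\Omega_{\rm goal}|\le1$. Such a coalition can keep $E_j$ from passing $\mathcal T$ [1, Theorem 3.1]. We say that $P_i$ *covers* $\mathbf x$ against $E_j$ if $f_{ij}(\mathbf x)\le0$.

**Lemma 3.1** (Covering Condition). *A coalition wins against $E_j$ if and only if its members together cover $\mathcal T$. A minimal winning coalition has at most three members.*

*Proof.* By [1, Lemma 3.1], the set $\{f_{ij}\ge0\}$ is strictly convex, and its interior is $\{f_{ij}>0\}\ni\mathbf x_{E_j}$.

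An uncovered point of $\mathcal T$ has a neighborhood inside $\bar{\mathbb E}(s,j)$, so in that case $s$ does not win. Conversely, suppose $\bar{\mathbb E}(s,j)\cap\Omega_{\rm goal}$ contains two points. Their midpoint satisfies $f_{ij}>0$ for all $i\in s$. The segment from it to $\mathbf x_{E_j}$ then meets $\mathcal T$ at an uncovered point.

The second claim is [1, Lemma 3.3]. It also follows from Helly's theorem for the planar convex sets $\mathcal T\cap\{f_{ij}>0\}$. ∎

For three pursuers, the covering condition is a real sentence of bounded size and degree, so it can be decided in polynomial time.

## 4 Maximum-Matching Capture Strategies

### 4.1 Maximum Matching

A *tuple* is a set of players consisting of an evader and a minimal coalition that wins against it. The feasible solutions of MBMC are exactly the packings of tuples. Let $\mathrm{OPT}$ be the largest size of such a packing.

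We first show that the problem is hard on real games. The interval encoding below is in the spirit of Spieksma [15]. The geometry is suggested by the weighted Voronoi diagrams of quadratic size of Aurenhammer and Edelsbrunner [16].

**Theorem 4.1** (Hardness for Actual Games). *There is $\varepsilon_0>0$ such that approximating $\mathrm{OPT}$ within $1-\varepsilon_0$ is NP-hard. This holds even if all capture radii are zero, all evaders have speed $1$, and every pursuer has speed $2$ or $4$.*

*Proof.* There is $\varepsilon_0>0$ such that MAX-2SAT, with each variable occurring at most three times, is NP-hard to approximate within $1-\varepsilon_0$ [17]. We build a game whose $\mathrm{OPT}$ is the largest number of simultaneously satisfiable clauses.

*Step 1: the tuples.* Give each variable its own six indices $b+1,\dots,b+6$, and let $1,\dots,n$ be all the indices. Assign to the occurrences of its majority sign, in order, the pairs
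$$\{b+1,b+2\},\quad\{b+3,b+4\},\quad\{b+5,b+6\}.$$
Break a tie between the signs arbitrarily. An occurrence of the other sign, if there is one, gets $\{b+2,b+3\}$. Two occurrences then have intersecting pairs exactly when they are complementary.

We use one pursuer for each index, one pursuer for each clause $c=1,2,\dots$, and one evader for each occurrence. Consider an occurrence in clause $c$ with pair $\{i,i+1\}$. We will arrange that the only minimal winning coalition against its evader consists of the index pursuers $i,i+1$ and the clause pursuer $c$. A packing is then a choice of mutually consistent literals from distinct clauses, which proves the theorem.

*Step 2: functions on the plane.* Write $\mathbf x=(x,y)\in\mathcal T$, and put $h=1/100$. Define
$$F_i=(x-i)^2-x^2,\qquad G_c=x^2+(y-40nc)^2-100n^2.$$
Fix an occurrence, and set $\bar F=(F_i+F_{i+1})/2$, $\xi=x-i-\frac12$ and $g=G_c-\bar F$. Then
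$$(F_i,F_{i+1},G_c)=(\bar F+\xi,\ \bar F-\xi,\ \bar F+g).$$
For $|\xi|\le h$ and $|g|\le2h$, these values of $\xi$ and $g$ are attained at the point $\mathbf w(\xi,g)$ with
$$x=i+\tfrac12+\xi,\qquad y=40nc+\sqrt{100n^2-2x^2+\xi^2+\tfrac14+g}.$$
The square root lies in $[9n,11n]$, and its argument differs by at most $7nh$ from that at $(\xi,g)=(0,0)$. Hence $\|\mathbf w(\xi,g)-\mathbf w(0,0)\|\le\sqrt2h$.

Choose a rational point $\mathbf w_0$ within $h/2$ of $\mathbf w(0,0)$, and define
$$H=\tfrac13(F_i+F_{i+1}+G_c)+\tfrac{14}3\|\mathbf x-\mathbf w_0\|^2+\tfrac h5 .$$
Then $\min\{F_i,F_{i+1},G_c\}\le H-h/5$ on all of $\mathcal T$.

Now consider the points $\mathbf w(-h,h)$, $\mathbf w(h,h)$ and $\mathbf w(0,-2h)$. The smallest of the three functions there is $F_i$, $F_{i+1}$ and $G_c$, respectively. The other two exceed the mean of the three by $2h/3$. Since $\|\mathbf x-\mathbf w_0\|\le2h$ at these points, $H$ exceeds that mean by less than $2h/5$. Moreover, every other $F_l$ exceeds $\bar F+1$ there, and every other $G_l$ exceeds $G_c+1$. So at each of the three points, all pursuer functions except the designated one exceed $H+h/5$.

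*Step 3: the players.* The functions $F_i$, $G_c$ and $H$ have quadratic part $a\|\mathbf x\|^2$ with $a=0$, $1$ and $5$. For each such function $\Phi$, completing the square gives
$$\frac{\|\mathbf x\|^2+3(\Phi(\mathbf x)+C_0)}{16}=\frac{\|\mathbf x-\mathbf p\|^2+z^2}{v^2},$$
with $v=4$, $2$ and $1$, respectively. Here $\mathbf p$ is rational, and one large integer $C_0$ makes every $z^2$ positive.

Place the corresponding player at height $z$ above $\mathbf p$, with speed $v$. Round the heights to distinct positive rationals so that each $\Phi$ changes by a constant of absolute value less than $h/10$. All numbers have polynomial length.

With zero radii, a pursuer covers $\mathbf x$ exactly when its function is at most that of the evader at $\mathbf x$. By Step 2, the three intended pursuers cover $\mathcal T$, and for each of them there is a point that no other pursuer covers. Lemma 3.1 completes the proof. ∎

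### 4.2 Approximation Algorithm

The algorithm runs local search repeatedly and forbids each run to reuse a pair of elements from an earlier solution. If some run overlaps an optimal packing substantially, that run already beats the usual ratio. Otherwise all runs are nearly as good as the first, and their average is thin. A thin fractional packing can be rounded almost without loss even after a little of the fractional optimum is mixed in, and this raises its value.

Two lemmas make this precise. For packings $A$ and $B$, let $\omega(A,B)$ be the number of sets of $B$ that share at least two elements with some set of $A$.

**Lemma 4.1** (Local Search with Overlap). *For $k\ge3$ and $\eta>0$, a polynomial-time algorithm finds a packing $A\subseteq\mathcal H$ such that every packing $B\subseteq\mathcal H$ satisfies*
$$3|B|+\omega(A,B)\le(k+1+\eta)|A|.$$

*Proof.* See Appendix A, which follows the analysis of [9, 10] and keeps track of the extra term $\omega$. ∎

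**Lemma 4.2** (Mixing). *For every $k$ and $\varepsilon\in(0,1)$ there is $\theta>0$ with the following property. Given a fractional packing $\phi$, a $\theta$-thin fractional packing $\psi$, and $0<\sigma\le1/(2k)$, a randomized polynomial-time algorithm finds a packing of expected size at least*
$$\sigma(1-k\sigma)|\phi|+(1-\sigma-\varepsilon)|\psi| .$$

*Proof.* See Appendix B. The method is the Rödl nibble [18], in the fractional setting of Kahn [19]. Note that $\phi$ need not be thin. ∎

Fix $k\ge3$ and define
$$\rho=\frac3{k+1},\qquad \sigma=\frac{1-\rho}{2k},\qquad g=\sigma(1-\rho-k\sigma)=\frac{(1-\rho)^2}{4k}.$$
Let $\theta$ be given by Lemma 4.2 for $\varepsilon=g/4$. Put
$$M=\lceil1/\theta\rceil,\qquad \delta_k=\frac{g}{8(k+2)4^M}.$$

**Algorithm 1** (Diversify and Mix).

1. Set $\mathcal H_1=\mathcal H$.
2. For $t=1,\dots,M$, compute $A_t\subseteq\mathcal H_t$ by Lemma 4.1 with $\eta=\delta_k$. Obtain $\mathcal H_{t+1}$ from $\mathcal H_t$ by deleting every set that shares at least two elements with some set of $A_t$.
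3. Let $\psi$ be the average of the indicator vectors of $A_1,\dots,A_M$. Compute a maximum fractional packing $\phi$ of $\mathcal H$ by linear programming.
4. Compute a packing $Q$ from $\phi$, $\psi$ and $\sigma$ by Lemma 4.2.
5. Return the largest of $A_1,\dots,A_M,Q$.

**Theorem 4.2** (Improved Approximation Ratio). *For every fixed $k\ge3$, Algorithm 1 runs in polynomial time and has ratio $3/(k+1)+\delta_k$ for $k$-set packing. Consequently, MBMC has a randomized polynomial-time algorithm with*

*(i) ratio $3/5+\delta_4$ on every instance;*

*(ii) ratio $3/4+\delta_3$ if some optimal solution uses no coalition of three pursuers.*

*Proof.* The running time is polynomial because $M$ is a constant. Write $\delta=\delta_k$, and let $B$ be an optimal packing, of size $\nu$. We may assume that $|A_t|\le(\rho+\delta)\nu$ for all $t$, since otherwise we are done.

Put $d_t=\nu-|B\cap\mathcal H_t|$. Then $d_1=0$ and $\omega(A_t,B\cap\mathcal H_t)=d_{t+1}-d_t$. Lemma 4.1 applied to $B\cap\mathcal H_t$ gives
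$$3(\nu-d_t)+(d_{t+1}-d_t)\le(k+1+\delta)|A_t|\le\big(3+(k+2)\delta\big)\nu. \tag{1}$$
Thus $d_{t+1}\le4d_t+(k+2)\delta\nu$. For $t\le M$ it follows that
$$d_t\le4^M(k+2)\delta\nu=g\nu/8.$$
The first inequality in (1) now gives
$$|A_t|\ge(\rho-\delta)(\nu-d_t)\ge(\rho-g/4)\nu ,$$
and hence $|\psi|\ge(\rho-g/4)\nu$.

By the deletion rule, a pair of distinct elements lies in a set of $A_t$ for at most one $t$. So $\psi$ is $(1/M)$-thin. Since $|\phi|\ge\nu$, Lemma 4.2 yields
$$\mathsf E|Q|\ge\Big[\sigma(1-k\sigma)+\Big(1-\sigma-\frac g4\Big)\Big(\rho-\frac g4\Big)\Big]\nu\ge\Big(\rho+\frac g2\Big)\nu\ge(\rho+\delta)\nu .$$

For MBMC, run the algorithm with $k=4$ on all tuples and with $k=3$ on the tuples having at most two pursuers. Return the larger result. ∎

**Remark 4.1.** Only the size of the coalitions is used. So (i) also applies to the bounded play region of [1, Section 5], and (ii) applies to the two-pursuer coalitions of [6]. The output is a feasible matching, so it can replace the matching step in the receding horizon strategy [1, Algorithm 2].

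## 5 Pursuers with a Small Advantage

Theorem 4.1 relies on coalitions that win or lose by very small margins. This section shows that such margins are the only obstacle to the ratio $1-\varepsilon$.

**Definition 5.1** (Advantage). Let $\lambda\ge1$. Pursuer $P_i$ *$\lambda$-covers* $\mathbf x$ against $E_j$ if $\|\mathbf x-\mathbf x_{P_i}\|\le\lambda R_{ij}(\mathbf x)$. A coalition *$\lambda$-wins* if its members together $\lambda$-cover $\mathcal T$.

By Lemma 3.1, this is the winning condition after all pursuer speeds and radii are multiplied by $\lambda$. An evader that starts inside an enlarged capture ball is captured at once.

**Theorem 5.1** (Near-Optimal Matching). *For every fixed $\varepsilon>0$, a randomized polynomial-time algorithm assigns disjoint $(1+\varepsilon)$-winning coalitions, of at most three pursuers each, to distinct evaders. The expected number of assigned evaders is at least $(1-\varepsilon)\mathrm{OPT}$, where $\mathrm{OPT}$ refers to the original game.*

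The proof uses randomly shifted dissections [20], linear grouping [21], and a configuration program on two block scales, as in throughput scheduling [22]. Expanding radii by $1+\varepsilon$ has precedent in capacitated covering [23].

We may assume that $1/\varepsilon\ge10$ is an integer. It suffices to obtain the advantage $\lambda=1+3\varepsilon$ and the ratio $1-O(\varepsilon)$.

### 5.1 Replacing Pursuers

Call $\mathbf x\in\mathcal T$ *near* $E_j$ if $\|\mathbf x-\mathbf x_{E_j}\|\le z_{E_j}/\varepsilon$. A coalition that $\lambda$-covers all near points $\lambda$-wins. Indeed, some member $P_i$ $\lambda$-covers the projection of $E_j$ onto $\mathcal T$. For any $\mathbf x\in\mathcal T$ that is not near, we then have
$$\|\mathbf x-\mathbf x_{P_i}\|\le\|\mathbf x-\mathbf x_{E_j}\|+\lambda(r_i+\alpha_{ij}z_{E_j})\le\lambda r_i+(1+\lambda\varepsilon)\alpha_{ij}\|\mathbf x-\mathbf x_{E_j}\|\le\lambda R_{ij}(\mathbf x).$$

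Say that $P_{i'}$ *replaces* $P_i$ against $E_j$ if it $\lambda$-covers every near point that $P_i$ covers. Replacing any members of a winning coalition therefore gives a $\lambda$-winning coalition.

A *link* is a pair $(j,i)$ of an evader and a pursuer. Its length is $L=\|\mathbf x_{E_j}-\mathbf x_{P_i}\|$.

**Lemma 5.1** (Ordered Classes). *Let $Q$ be a cube of side $d$. Consider the links of length at least $\varepsilon d$ that have exactly one end in $Q$. In polynomial time they can be split into at most $C$ linearly ordered classes, where the integer $C$ depends only on $\varepsilon$, so that the following holds. If $(j',i')$ precedes $(j,i)$ in a class, then $P_{i'}$ replaces $P_i$ against $E_j$.*

*Proof.* If $P_i$ covers $\mathbf x\in\mathcal T$, then $R_{ij}(\mathbf x)\ge\max\{L/2,z_{E_j}\}$ by the triangle inequality and $\alpha_{ij}>1$. Suppose that
$$v_{P_{i'}}\ge v_{P_i},\qquad \|\mathbf x_{P_i}-\mathbf x_{P_{i'}}\|+|r_i-r_{i'}|\le\varepsilon\max\{L/2,z_{E_j}\}. \tag{2}$$
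Then $\|\mathbf x-\mathbf x_{P_{i'}}\|\le(1+\varepsilon)R_{ij}(\mathbf x)$ and $R_{i'j}(\mathbf x)\ge(1-\varepsilon)R_{ij}(\mathbf x)$. Since $(1+\varepsilon)/(1-\varepsilon)\le\lambda$, condition (2) implies that $P_{i'}$ replaces $P_i$.

*Case 1: the pursuer is in $Q$.* Let $L_0$ be the least distance between a pursuer in $Q$ and an evader, and put $D=L_0+d$. By Assumption 2.1, all pursuers in $Q$ have radius at most $2D$. All links in this case have $L\ge\max\{L_0,\varepsilon d\}\ge\varepsilon D/2$.

So the vectors $(\mathbf x_{P_i},r_i)$ lie in a subset of $\mathbb R^4$ of diameter $O(D)$, while the tolerance in (2) is at least $\varepsilon^2D/4$. A grid gives a bounded number of classes within which that tolerance is met. Order each class by decreasing pursuer speed.

*Case 2: the evader is in $Q$.* Let $\mathbf q$ be the position of a lowest evader in $Q$, and let $z_0$ be its height. Put $D=z_0+d$ and $\ell_i=\|\mathbf x_{P_i}-\mathbf q\|$. Then $r_i<\ell_i$.

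For links with $\ell_i\le2D/\varepsilon^2$, the vectors $(\mathbf x_{P_i},r_i)$ lie in a set of diameter $O(D/\varepsilon^2)$. The tolerance in (2) is again at least $\varepsilon^2D/4$, so we proceed as in Case 1.

Put all remaining links in one class, ordered by increasing
$$t_i=\frac{(1-\varepsilon)\ell_i-r_i}{v_{P_i}}.$$
Every point near an evader in $Q$ lies within $2D/\varepsilon$ of $\mathbf q$. This is at most $\varepsilon\ell_i$ for every pursuer of the class. If $P_i$ covers a near point $\mathbf x$ against $E_j$, it follows that $t_i\le\|\mathbf x-\mathbf x_{E_j}\|/v_{E_j}$. If also $t_{i'}\le t_i$, then $(1-\varepsilon)\ell_{i'}\le R_{i'j}(\mathbf x)$, and therefore
$$\|\mathbf x-\mathbf x_{P_{i'}}\|\le(1+\varepsilon)\ell_{i'}\le\lambda R_{i'j}(\mathbf x). \qquad ∎$$

### 5.2 Proof of Theorem 5.1

Put $K_1=1$. For $1\le l\le1/\varepsilon$, define the constants
$$b_l=8K_l/\varepsilon,\qquad G_l=b_l/\varepsilon^2,\qquad K_{l+1}=32CG_l/\varepsilon .$$

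*Step 1: a random dissection.* Choose coordinates in which the players are integer points of $[0,\Delta)^3$, with $\Delta$ a power of two. Translate them by a uniformly random vector in $\{0,\dots,\Delta-1\}^3$. Divide $[0,2\Delta)^3$ recursively into eight half-open cubes, down to side $1$. The cubes that contain a player are the *cells*. They form a tree of polynomial size.

A link of length $L$ is *bad* if some cell of side greater than $L/\varepsilon$ contains exactly one of its ends. The grids are nested, and a grid of side $d$ separates the ends with probability at most $\sqrt3L/d$. So a link is bad with probability at most $2\varepsilon$.

Delete every tuple that contains a bad link. The remaining optimum has expectation at least $(1-6\varepsilon)\mathrm{OPT}$. From now on we consider only the remaining tuples and their links.

*Step 2: a linear program.* A *region* is the set of players in a cell, minus those in at most eight of its subcells. There are polynomially many regions.

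Maximize $|\phi|$ over fractional packings of tuples, subject to the following constraints. For every region $U$ and every $l\le1/\varepsilon$, introduce variables $\mu_X\ge0$, indexed by the packings $X$ of at most $b_l$ tuples that each meet $U$. Require
$$\sum_{X\ni T}\mu_X=\phi_T\ \ \text{for all }T\text{ meeting }U,\qquad \sum_X\mu_X\le1+\frac1{b_l}\sum_{T\cap U\ne\emptyset}\phi_T. \tag{3}$$
The program has polynomial size. Every packing is feasible, since its tuples meeting $U$ can be split into groups of size $b_l$ and one smaller group. Hence the optimal value $W=|\phi|$ satisfies $\mathsf EW\ge(1-6\varepsilon)\mathrm{OPT}$.

*Step 3: partitions.* The players have total load at most $4W$. For each $l$, process the cells from the bottom up. Mark a cell if its players outside previously marked cells have total load at least $K_l$. This marks at most $4W/K_l$ cells. Then also mark all their lowest common ancestors, and the root. At most $8W/K_l$ cells other than the root are marked.

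Group the players by the smallest marked cell containing them, and call this partition $\Pi_l$. Each part has load at most $8K_l$, because each of the at most eight children of a cell passes up load less than $K_l$. Each part is a region, because each child of a marked cell contains at most one maximal marked cell.

The *mass* of a link is the total weight of the tuples containing it. Each mass is at most $1$, and the masses sum to at most $3W$. The *level* of a link is the largest $l$ for which $\Pi_l$ separates its ends, or $0$ if there is none. Fix $l\in\{1,\dots,1/\varepsilon\}$ such that the links of level $l$ have total mass at most $3\varepsilon W$.

Call a link *external* if $\Pi_l$ separates its ends. An external link of level $l'>l$ has exactly one end in some non-root cell marked for $\Pi_{l'}$. It is not bad, so it belongs to one of the classes that Lemma 5.1 gives for this cell. Assign it to one such class. The number of classes used is at most
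$$\sum_{l'>l}\frac{8CW}{K_{l'}}\le\frac{16CW}{K_{l+1}}=\frac{\varepsilon W}{2G_l}. \tag{4}$$

*Step 4: sampling.* For a part $U$ of $\Pi_l$, constraint (3) gives $\sum_X\mu_X\le1+\varepsilon$. Independently for each part, draw a packing $X_U$, choosing $X$ with probability $\mu_X/(1+\varepsilon)$ and the empty packing otherwise.

*Select* a tuple if it is drawn by the part containing its evader. Selected tuples have distinct evaders, and their expected number is $W/(1+\varepsilon)$. A selected tuple *keeps* those of its pursuers that lie in the same part as its evader.

An external link is *demanded* if it lies in a tuple drawn by the part of its evader. It is *supplied* if it lies in a tuple drawn by the part of its pursuer. Each event has probability equal to the mass of the link divided by $1+\varepsilon$. Because each $X_U$ is a packing, a pursuer is kept by at most one tuple or belongs to at most one supplied link, and never both.

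*Step 5: serving the demands.* Write $G=G_l$ and $b=b_l$. Cut each class, in its order, into consecutive blocks of mass in $[G,G+1)$, except that the last block may be lighter. In each block, serve as many demanded links as possible by the pursuers of distinct supplied links of the preceding block. These are valid replacements by Lemma 5.1.

Discard every selected tuple with an unserved demand. The others give disjoint $\lambda$-winning coalitions. It remains to bound the expected number of unserved demands.

Links of level $l$ contribute at most $3\varepsilon W$. By (4), the first blocks of the classes contribute at most $\varepsilon W$.

Consider two consecutive blocks. The number of demands in the second and the number of supplies in the first are each sums, over the parts, of independent variables with values in $[0,3b]$. Each therefore has variance at most $3b(G+1)\le6bG$. The mean demand exceeds the mean supply by at most $1$. So the expected shortage is at most $1+2\sqrt{6bG}$.

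There are at most $3W/G$ such pairs of blocks. Together they contribute at most
$$\frac{3W}G\big(1+2\sqrt{6bG}\big)=O(\varepsilon)W .$$
The expected output is thus at least $(1-O(\varepsilon))\mathrm{OPT}$. ∎

## 6 Conclusion

This paper improved the guarantee for matching pursuit coalitions with evaders to $3/5+\delta$, beyond both the bound stated in [1] and the bound from general set packing. It showed that actual games admit no approximation scheme unless P = NP, and that they admit one as soon as the pursuers have an arbitrarily small advantage. The algorithms are of theoretical interest, since their running times have very large exponents. The optimal ratio without an advantage lies between $3/5+\delta_4$ and $1-\varepsilon_0$, and determining it remains open.

## Appendix A: Proof of Lemma 4.1

Let $q=\lceil3/\eta\rceil$. Start from the empty packing, and apply Lemma 2.1 with $r=c\log(|\mathcal H|+2)$ and pathwidth $w$ until it finds no improvement. The constants $c$ and $w$ depend only on $k$ and $q$, and are taken large enough for the packings built below. This takes polynomial time. Let $A$ be the result.

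A set in $A\cap B$ meets no other set of $A\cup B$, and it contributes at most $4\le k+1$ to the left side of the claimed inequality. So we may remove these sets and assume $A\cap B=\emptyset$. The bipartite intersection graph between $A$ and $B$ has maximum degree at most $k$.

*Step 1: peeling.* Put $A_0=A$ and $B_0=B$. For $l=0,\dots,q-1$, let $Y_l$ consist of the sets of $B_l$ with at most one neighbor in $A_l$. We show by induction that each has exactly one such neighbor, called its *partner*, and that the partners are distinct. Deleting $Y_l$ and the partners gives $B_{l+1}$ and $A_{l+1}$.

For $X\subseteq B_l$, let $\operatorname{cl}X$ be the smallest family that contains $X$ and, with each member, the partners of all its neighbors outside $A_l$. The neighbors of a deleted set of $B$ are its partner and sets deleted in earlier rounds. Therefore
$$|\operatorname{cl}X|-|N(\operatorname{cl}X)|=|X|-|N(X)\cap A_l|. \tag{5}$$
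Also, $N[\operatorname{cl}\{T\}]$ lies within distance $2l+1$ of $T$, so it has bounded size.

By (5), a set of $Y_l$ with no neighbor in $A_l$, or two sets with the same neighbor, would give an improving packing of bounded size. This is impossible, and the induction is complete.

Since the partners are distinct, we can fix $l<q$ with $|Y_l|\le|A|/q$. Let $\Gamma$ be the multigraph on $A_l$ whose edges are the sets of $B_l$ with exactly two neighbors in $A_l$.

*Step 2: $\Gamma$ has at most $(1+1/q)|A_l|$ edges.* Suppose otherwise. Take a nonempty subgraph with the fewest vertices among those having at least $1+1/q$ times as many edges as vertices. It is connected and has a vertex of degree at least $3$. It has no vertex of degree at most $1$ and no path of $q$ vertices of degree $2$, since these could be deleted.

Suppress the vertices of degree $2$. The result is a multigraph $\Gamma'$, possibly with loops, of minimum degree at least $3$. Each of its edges $e$ stands for a family $X_e\subseteq B_l$ of at most $q$ sets. Put $Z_e=N[\operatorname{cl}X_e]$, and say that $e$ and $e'$ *interact* if $Z_e\cap Z_{e'}\ne\emptyset$. By the degree and distance bounds, each edge interacts with at most $\gamma$ edges, where $\gamma\ge1$ depends only on $k$ and $q$. Choose an integer $\beta$ with $(3/2)^\beta\ge4\gamma$.

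Grow a tree in $\Gamma'$ from any root. The depth of a tree edge is that of its deeper end. In round $t=0,1,\dots$, examine one at a time the unexamined edges at vertices of depth $t$:

- If the edge interacts with a tree edge of depth at most $t-\beta$, call it *blocked*.
- Otherwise, if its other end is not yet in the tree, add it to the tree.
- Otherwise, call it *closing*.

Stop when two closing edges have been found.

Let $n_t$ be the number of tree vertices of depth at most $t$, with $n_t=0$ for $t<0$. Suppose round $t$ ends with at most one closing edge found so far. At most $\gamma n_{t-\beta}$ edges have been blocked. Counting edge ends at the $n_t$ vertices gives
$$3n_t\le2(n_t-1)+(n_{t+1}-n_t)+2+2\gamma n_{t-\beta}.$$
Thus $n_{t+1}\ge2n_t-2\gamma n_{t-\beta}$, and by induction $n_{t+1}\ge\frac32n_t$. So the process stops after $O(\log(|A|+1))$ rounds.

Take the two closing edges and the tree paths from their ends to the root. These edges span one vertex fewer than their number. Let $X$ be the union of their families $X_e$. By (5), $\operatorname{cl}X$ is improving, and it has size $O(\log(|A|+1))$.

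For each integer $t$, form a bag by uniting the sets $Z_e$ over the two closing edges and the chosen tree edges with depth in $[t,t+\beta]$. At most four chosen tree edges have any given depth, so the bags have bounded size. Every edge induced on $N[\operatorname{cl}X]$ lies inside some $Z_e$, and hence in a bag. Interacting tree edges differ in depth by at most $\beta$, so the bags containing any given vertex are consecutive.

This is a path decomposition of bounded width, which contradicts the choice of $A$.

*Step 3: counting.* For $S\in A$, let $\omega_S$ be the number of $T\in B$ with $|S\cap T|\ge2$. Then $\omega(A,B)\le\sum_S\omega_S$. The degree of $S$ is at most $k-\omega_S$, and $\omega_S\le\lfloor k/2\rfloor\le k-2$.

Count the edges between $A_l$ and $B_l$. Every set of $B_l$ has at least three neighbors in $A_l$, except the sets of $Y_l$, which have one, and the edges of $\Gamma$, which have two. Hence
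$$3|B_l|\le\sum_{S\in A_l}(k-\omega_S)+\frac{2|A|}q+\Big(1+\frac1q\Big)|A_l| .$$
Each pair deleted in Step 1 contributes at most $3+(k-2)=k+1$ to $3|B|+\sum_S\omega_S$. Adding these contributions gives
$$3|B|+\omega(A,B)\le(k+1+3/q)|A|. \qquad ∎$$

## Appendix B: Proof of Lemma 4.2

We first analyze one round.

**Claim.** *Let $0<p\le1/(2k)$ and $k\theta\le1$. Let $\phi$ be a fractional packing and $\psi$ a $\theta$-thin fractional packing. One can draw a packing $Q$ from the support of $\phi$, together with a $2\theta$-thin fractional packing $\psi'$, such that*
$$\mathsf E|Q|\ge p(1-kp)|\phi|,\qquad \mathsf E|\psi'|\ge(1-p-k^{3/2}\theta^{1/2})|\psi| .$$
*The support of $\psi'$ consists of sets in the support of $\psi$ that meet no set of $Q$.*

*Proof.* Sample each set $S$ independently with probability $p\phi_S$. Let $Q$ consist of the sampled sets that meet no other sampled set. The sets meeting a given set have total sampling probability at most $kp$, which gives the bound on $\mathsf E|Q|$.

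An element or a set *survives* if no sampled set touches it. The survival probabilities of an element $u$ and a set $T$ satisfy $\pi_u\ge1-p$ and $\pi_T\ge1-kp\ge\frac12$. Put
$$\tilde\psi_T=\frac{(1-p)\psi_T}{\pi_T}\,\mathbf 1[T\text{ survives}].$$
Then $\tilde\psi\le2\psi$ and $\mathsf E|\tilde\psi|=(1-p)|\psi|$.

Let $Z_u=\sum_{T\ni u}\tilde\psi_T$, which vanishes unless $u$ survives. Condition on the survival of $u$. For $T\ni u$, the mean of $\tilde\psi_T$ is now $m_T=(1-p)\psi_T/\pi_u\le\psi_T$. So the mean $m$ of $Z_u$ satisfies $m\le\psi(u)\le1$.

For $T,T'\ni u$, let $\mathcal S(T,T')$ be the family of sets that avoid $u$ and meet both $T$ and $T'$. Their total sampling probability is at most $kp\le\frac12$. By independence,
$$\operatorname{Cov}(\tilde\psi_T,\tilde\psi_{T'})=m_Tm_{T'}\Big(\prod_{S\in\mathcal S(T,T')}\frac1{1-p\phi_S}-1\Big)\le2\psi_T\psi_{T'}\sum_{S\in\mathcal S(T,T')}p\phi_S .$$
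For a fixed $S\not\ni u$, thinness shows that the sets $T'\ni u$ meeting $S$ have total $\psi$-weight at most $k\theta$. Summing over $T'$, then $S$, then $T$ gives
$$\operatorname{Var}Z_u\le2\,\psi(u)\cdot kp\cdot k\theta\le k\theta\,\psi(u).$$

For $0<\tau\le1$ we have
$$(Z_u-1)_+\le(Z_u-m-\tau)_++(m+\tau-1)_+\le\frac{(Z_u-m)^2}{4\tau}+\tau m .$$
Taking $\tau=\sqrt{k\theta}/2$ gives $\mathsf E(Z_u-1)_+\le\sqrt{k\theta}\,\psi(u)$. The same bound then holds without the conditioning.

Obtain $\psi'$ from $\tilde\psi$ by reducing weights at each overloaded element until its load is $1$. The total reduction is at most $\sum_u(Z_u-1)_+$. Since $\sum_u\psi(u)\le k|\psi|$, the claim follows. ∎

Now choose a rational $p>0$ with $kp\le\varepsilon/8$, and an integer $J$ with $(1-p)^J\le\varepsilon/8$. Then choose $\zeta\in(0,\varepsilon/2]$ so small that
$$p(1-kp)\sum_{t=0}^{J-1}(1-p-\zeta)^t\ge1-\varepsilon/2 .$$
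Finally, choose $\theta$ with $k^{3/2}(2^J\theta)^{1/2}\le\zeta$.

Apply the Claim once to $\phi$ and $\psi$, with $\sigma$ in place of $p$. This gives a packing $Q_0$ and a fractional packing $\psi_1$ with
$$\mathsf E|Q_0|\ge\sigma(1-k\sigma)|\phi|,\qquad \mathsf E|\psi_1|\ge(1-\sigma-\zeta)|\psi|.$$

For $t=1,\dots,J$, apply the Claim with parameter $p$ and with both fractional packings equal to $\psi_t$, which is $2^t\theta$-thin. This gives $Q_t$ and $\psi_{t+1}$ with
$$\mathsf E|Q_t|\ge p(1-kp)\,\mathsf E|\psi_t|,\qquad \mathsf E|\psi_{t+1}|\ge(1-p-\zeta)\,\mathsf E|\psi_t| .$$

The union of $Q_0,\dots,Q_J$ is a packing. Its expected size is at least
$$\sigma(1-k\sigma)|\phi|+(1-\varepsilon/2)(1-\sigma-\zeta)|\psi|\ge\sigma(1-k\sigma)|\phi|+(1-\sigma-\varepsilon)|\psi| .$$
The number of rounds is constant, so the running time is polynomial. ∎

## References

[1] R. Yan, X. Duan, Z. Shi, Y. Zhong and F. Bullo. Matching-based capture strategies for 3D heterogeneous multiplayer reach-avoid differential games. arXiv:1909.11881, 2019.

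[2] M. Chen, Z. Zhou and C. J. Tomlin. Multiplayer reach-avoid games via pairwise outcomes. *IEEE Trans. Automatic Control*, 62, 2017.

[3] R. Yan, Z. Shi and Y. Zhong. Task assignment for multiplayer reach-avoid games in convex domains via analytical barriers. arXiv:1904.02789, 2019.

[4] W. Huang, L. Liang, N. Xu and F. Deng. Dominance regions of pursuit-evasion games in non-anticipative information patterns. arXiv:2502.02932, 2025.

[5] S. Ivanov and E. Koshkin. Discrete-time optimal pursuit in reach-avoid games. arXiv:2612.07371, 2026.

[6] R. Yan, X. Duan, R. Zou, X. He, Z. Shi and F. Bullo. Multiplayer homicidal chauffeur reach-avoid games: a pursuit enclosure function approach. arXiv:2311.02389, 2023.

[7] P. Vijay. Geometric coherence via weighted matching for 3D heterogeneous multi-agent reach-avoid games. arXiv:2610.06882, 2026.

[8] C. A. J. Hurkens and A. Schrijver. On the size of systems of sets every $t$ of which have an SDR, with an application to the worst-case ratio of heuristics for packing problems. *SIAM J. Discrete Math.*, 2, 1989.

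[9] M. Cygan, F. Grandoni and M. Mastrolilli. How to sell hyperedges: the hypermatching assignment problem. *SODA*, 2013.

[10] M. Cygan. Improved approximation for 3-dimensional matching via bounded pathwidth local search. *FOCS*, 2013.

[11] M. Fürer and H. Yu. Approximating the $k$-set packing problem by local improvements. *ISCO*, 2014.

[12] M. Hajiaghayi and D. Mittal. Settling the approximability of $k$-set packing, $k$-dimensional matching, and $k$-matroid intersection. arXiv:2612.07662, 2026.

[13] M. Hu, J. Ma, J. Wu, A. Zhang and Y. Chen. Almost tight bound for weighted $k$-set packing. arXiv:2612.06893, 2026.

[14] W. Tong and Y. Xu. Breaking the $\sqrt3$ barrier for maximum weighted 3-set packing. arXiv:2610.10036, 2026.

[15] F. C. R. Spieksma. On the approximability of an interval scheduling problem. *J. Scheduling*, 2, 1999.

[16] F. Aurenhammer and H. Edelsbrunner. An optimal algorithm for constructing the weighted Voronoi diagram in the plane. *Pattern Recognition*, 17, 1984.

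[17] P. Berman and M. Karpinski. On some tighter inapproximability results. *ICALP*, 1999.

[18] V. Rödl. On a packing and covering problem. *European J. Combin.*, 6, 1985.

[19] J. Kahn. A linear programming perspective on the Frankl–Rödl–Pippenger theorem. *Random Structures & Algorithms*, 8, 1996.

[20] S. Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. *J. ACM*, 45, 1998.

[21] W. Fernandez de la Vega and G. S. Lueker. Bin packing can be solved within $1+\varepsilon$ in linear time. *Combinatorica*, 1, 1981.

[22] S. Im, S. Li and B. Moseley. Breaking $1-1/e$ barrier for nonpreemptive throughput maximization. *SIAM J. Discrete Math.*, 34, 2020.

[23] S. Bandyapadhyay, S. Bhowmick, T. Inamdar and K. Varadarajan. Capacitated covering problems in geometric spaces. arXiv:1707.05170, 2017.
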